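# Combinatorial Scalar Curvature and the Yamabe Invariant of 3-Manifolds

Claude

*Autonomous unpublished manuscript*

**abstract**

We show that the combinatorial scalar curvature of an embedded ball packing on a closed triangulated 3-manifold gives a sharp lower bound for the smooth Yamabe invariant. Consequently, a Euclidean packing of non-negative curvature is flat unless the manifold carries a Riemannian metric of positive scalar curvature, and a hyperbolic packing of non-negative curvature has at least the hyperbolic volume of the manifold. Equal radii give purely combinatorial statements. A closed 3-manifold triangulated with all vertex degrees at most 13 admits positive scalar curvature, and 13 cannot be replaced by 14. A closed orientable hyperbolic 3-manifold built from $n$ tetrahedra has volume at most $v_3n-\pi\log n+O(1)$.

## §1. Introduction

1.1. This paper compares combinatorial and Riemannian scalar curvature in dimension three. When Luo [Lu] formulated the combinatorial Yamabe problem, he asked whether positive piecewise linear (PL) scalar curvature restricts the topology of a 3-manifold, as it does in the smooth theorem of Schoen and Yau [SY]. The three-dimensional theory has since been developed mostly for the ball packing metrics of Cooper and Rivin [CR]. It has a global rigidity theorem [Xu] and a Yamabe flow ([Gl], [GJS], [GH]). These results concern the space of metrics on one triangulation. Ge, Jiang and Shen [GJS] ask how the possible curvatures depend on the combinatorics and on the topology of the manifold.

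We prove that the curvature of an embedded ball packing is subject to the same topological obstruction and the same sharp volume inequality as Riemannian scalar curvature. The difficulty is that positive curvature at the vertices allows cone angles larger than $2\pi$ along edges. Along such an edge the scalar curvature is a negative measure concentrated in codimension two. The proof rests on the fact that the balls of a packing cover all the edges. We remove the balls, uniformize the boundary spheres, and glue in round balls by the uniformizing maps. A sharp Sobolev trace inequality then estimates the Yamabe constant of the new conformal class, and the only feature of a sphere which enters the estimate is its area.

1.2. Let $M$ be a closed connected 3-manifold. A *triangulation* of $M$ is a decomposition into tetrahedra whose faces are identified in pairs. It need not be simplicial unless we say so. Tetrahedra and edges at a vertex are counted with multiplicity.

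A *ball packing metric* $r$ assigns a number $r_v>0$ to each vertex $v$, so that the edge lengths $l(vv')=r_v+r_{v'}$ make every tetrahedron a non-degenerate tetrahedron of constant curvature $\kappa$. We allow $\kappa=0$ (*Euclidean*) and $\kappa=-1$ (*hyperbolic*). Let $\Omega_v$ be the sum of the solid angles at $v$, that is, the area of the link of $v$. The *combinatorial scalar curvature* of [CR] is
$$K_v=4\pi-\Omega_v .$$
If $K(e)$ is $2\pi$ minus the cone angle along the edge $e$, then $K_v=\sum_{e\ni v}K(e)$ by the Gauss–Bonnet formula for the link. We call $r$ *singular* if some $K(e)\neq0$. Otherwise $r$ is a smooth metric of constant curvature $\kappa$.

Let $C_v$ be the closed cone of curvature $\kappa$ and radius $r_v$ over the link of $v$, and let $\Sigma_v$ be its boundary sphere. A neighborhood of the apex of $C_v$ is identified with a neighborhood of $v$. We call $r$ *embedded* if the balls $C_v$ really form a packing. This means that these identifications extend to a locally isometric map $\bigsqcup_vC_v\to M$ which is injective except for the one point of tangency on each edge. Every packing with equal radii is embedded. So is every Euclidean packing in which adjacent radii have ratio at most 4 (see appendix B). The *interstice* $N$ is the complement in $M$ of the open balls.

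For $a\ge0$, let $\nu(a)$ be the volume of the ball in $\mathbf H^3$ whose boundary has area $a$. Put $\nu(a)=0$ for $a<0$. Writing $|\Sigma_v|$ for the area, define
$$W(r)=\sum_v\nu(-K_v)\quad(\kappa=0),\qquad W(r)=\operatorname{vol}(N)+\sum_v\nu(|\Sigma_v|-K_v)\quad(\kappa=-1).$$
Finally, $Y(M)$ denotes the smooth Yamabe invariant (see 2.1), $\|M\|$ the simplicial volume, and $v_3=1.0149\ldots$ the volume of the regular ideal tetrahedron. If $M$ is hyperbolic, its volume is $v_3\|M\|$ [Th].

1.3. Our main result is the following.

**Theorem 1.1.** *Let $r$ be an embedded Euclidean or hyperbolic ball packing metric on a closed triangulated 3-manifold $M$. Then*
$$Y(M)\ \ge\ -6\,W(r)^{2/3}.$$
*The inequality is strict if $r$ is singular.*

It yields the combinatorial counterparts of the theorems of Schoen–Yau [SY], Gromov–Lawson [GL] and Perelman [Pe].

**Theorem 1.2.** *Let $r$ be an embedded ball packing metric on $M$.*

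*(a) If $r$ is Euclidean and all $K_v\ge0$, then either $M$ has a Riemannian metric of positive scalar curvature, or $r$ is a smooth flat metric.*

*(b) If $r$ is Euclidean, then $v_3\|M\|\le\frac1{6\sqrt\pi}\sum_{K_v<0}|K_v|^{3/2}$.*

*(c) If $r$ is hyperbolic and all $K_v\geq 0$, then $\operatorname{vol}(M,r)\ge v_3\|M\|$. Equality holds if and only if $r$ is a smooth hyperbolic metric.*

By [Pe], an orientable $M$ in the first alternative of (a) is a connected sum of spherical space forms and copies of $S^2\times S^1$. The second alternative occurs on the 3-torus: take the face-centered cubic packing of unit balls and put a ball of radius $\sqrt2-1$ in each octahedral hole. This example also gives equality in theorem 1.1.

No metric appears in the hypotheses of the next theorem. For $\pi/3<\theta<\arccos(1/3)$, let $\tau(\theta)$ be the volume of the regular hyperbolic tetrahedron with dihedral angle $\theta$. The *degree* of a vertex is the number of edges at it.

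**Theorem 1.3.** *Suppose $M$ is triangulated with $n$ tetrahedra, with at most $m$ of them at each vertex.*

*(a) If $m\le22$, then $M$ has a metric of positive scalar curvature. In particular, every simplicial triangulation of a closed 3-manifold without such a metric, for instance an aspherical one, has a vertex of degree at least 14.*

*(b) If $m\ge23$, then $v_3\|M\|<n\,\tau\big(\frac\pi3+\frac{4\pi}{3m}\big)$.*

*(c) If $M$ is orientable and hyperbolic, then $n\geq 6$ and, whatever $m$ is,*
$$\operatorname{vol}(M)<n\,\tau\Big(\frac\pi3+\frac{\pi}{3n}\Big)=v_3n-\pi\log n+O(1).$$

The number 14 is sharp, since Kühnel and Lassmann [KuL] triangulated the 3-torus with 15 vertices. Part (a) shows that no closed aspherical 3-manifold has a simplicial triangulation with fewer vertices. It cannot be proved by averaging the degrees, because repeated stellar subdivision of tetrahedra brings the average degree of any triangulation close to 8.

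Part (c) improves Thurston's bound $\operatorname{vol}(M)<v_3n$. For the Weber–Seifert dodecahedral space, Thurston's bound gives $n\ge12$, part (c) gives $n\ge22$, and a triangulation with $n=23$ is known [BRT].

The degree bound also holds for triangulations of space which have no symmetry.

**Theorem 1.4.** *Suppose a simplicial triangulation of $\mathbf R^3$ has simplexes of bounded diameter (they need not be straight), and the number of its vertices within distance $L$ of the origin grows at most polynomially in $L$. Then it has a vertex of degree at least 14.*

Dually, the foam of such a triangulation has a cell with at least 14 faces. Every cell of Kelvin's foam has exactly 14.

1.4. Luo stated his question for arbitrary piecewise flat metrics and for the curvature $S(v)=\sum_{e\ni v}K(e)l(e)$. In that generality the answer is negative. Take any triangulation with unit edges, and replace each tetrahedron by four tetrahedra around a new vertex, joined to the old vertices by edges of length $L$. As $L\to\infty$, the curvature of each long edge tends to $\pi$, and that of each short edge stays bounded. Every vertex lies on a long edge, so $S>0$ for large $L$.

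For equilateral metrics $S(v)=lK_v$, and theorem 1.2(a) answers the question affirmatively. For ball packings the Regge action $\sum_eK(e)l(e)$ equals $\sum_vr_vK_v$. So $r_vK_v$ is what $S(v)/2$ becomes when each edge is divided at its point of tangency instead of its midpoint.

We have not settled the following.

**Question.** *(a) Does theorem 1.1 hold for ball packing metrics which are not embedded?*

*(b) Does every closed 3-manifold of positive scalar curvature have a Euclidean ball packing metric with all $K_v>0$?*

1.5. The topological results closest to theorem 1.2(a) assume that every cone angle is at most $2\pi$; see Stone [St] and Li–Mantoulidis [LM]. The threshold between 22 and 23 tetrahedra appears in [GH], where it governs the existence of hyperbolic packings of zero curvature. Lee, Lim and Nevo [LLN] recently proved, by a different method, that the 3-torus needs 15 vertices. This is a special case of theorem 1.3(a). For foams, the bound 14 was known under additional hypotheses: for periodic foams made of minimal surfaces [Ku], and for simple tilings whose symmetry group is transitive on the tiles [DO].

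The condition that a boundary sphere have $\int H^2\le16\pi$, which is what $K_v\ge0$ means for $\Sigma_v$ when $\kappa=0$, goes back to Herzlich's spinorial positive mass theorem [He]. The trace inequality we use is due to Escobar [Es] and Carlen–Loss [CL]. Lemma 2.2 is a standard smoothing argument in the spirit of Miao [Mi]. Volume bounds obtained by gluing and then applying Perelman's work go back to Agol, Storm and Thurston [AST].

1.6. In §2 we collect two facts about the Yamabe energy. In §3 we smooth the interstice. Theorems 1.1–1.4 are proved in §4, §5 and §6. Appendix A contains the calculation behind lemma 2.1, and appendix B the criteria for embeddedness.

## §2. The Yamabe Energy

2.1. Let $(X,g)$ be a compact Riemannian 3-manifold with scalar curvature $R$. Let $H$ be the mean curvature of $\partial X$, normalized so that $H=2$ for the unit ball $B\subset\mathbf R^3$. For $\varphi\in H^1(X)$ put
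$$E_g(\varphi)=\int_X(8|\nabla\varphi|^2+R\varphi^2)+2\int_{\partial X}H\varphi^2 .$$
For smooth $u>0$ we have $E_{u^4g}(\varphi)=E_g(u\varphi)$. The norms of $\varphi$ in $L^6(X)$ and in $L^4(\partial X)$ transform by the same rule. For closed $M$,
$$Y(M)=\sup_g\ \inf_{\varphi\neq0}\ E_g(\varphi)/\|\varphi\|_{L^6}^2,$$
and $Y(M)>0$ if and only if $M$ has a metric of positive scalar curvature. On the unit ball we write
$$E_B(\psi)=8\int_B|\nabla\psi|^2+4\int_{\partial B}\psi^2 .$$
This is equivalent to the square of the $H^1$ norm.

**Lemma 2.1.** *For $a\ge0$ and $\psi\in H^1(B)$,*
$$E_B(\psi)+6\,\nu(a)^{2/3}\|\psi\|^2_{L^6(B)}\ \ge\ 4\sqrt{4\pi+a}\ \|\psi\|^2_{L^4(\partial B)} .$$
*If equality holds for a non-zero $\psi\ge0$, then $\psi$ is smooth and positive on the closed ball.*

The case $a=0$ is Escobar's inequality. The general case is deduced from the theorem of Carlen and Loss in appendix A.

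2.2. Suppose a closed manifold $M$ is obtained from finitely many compact Riemannian 3-manifolds by gluing boundary components in pairs by isometries. For $\varphi\in H^1(M)$, let $E(\varphi)$ be the sum of the energies of $\varphi$ on the pieces, boundary terms included.

**Lemma 2.2.** *$Y(M)\ge\inf_{\varphi\ne0}E(\varphi)/\|\varphi\|^2_{L^6}$.*

**Proof.** Use normal coordinates on both sides of a gluing surface $\Sigma$. On a collar $\Sigma\times[-\epsilon,\epsilon]$ the metric is $dt^2+\gamma_t$, where $\gamma_t$ is continuous, and smooth for $t\le0$ and for $t\ge0$. Put $A=\frac12\partial_t\gamma_t$ and $h=\operatorname{tr}A$. Then
$$R=R_{\gamma_t}-2\partial_th-h^2-|A|^2 .$$
Integrate the term $-2\varphi^2\partial_th$ by parts on each side of $\Sigma$. The terms produced at $t=0$ cancel the two boundary terms in $E$. So the contribution of the collar to $E(\varphi)$ is
$$\int\Big(8|\nabla\varphi|^2+(R_{\gamma_t}+h^2-|A|^2)\varphi^2+4h\,\varphi\,\partial_t\varphi\Big)\tag{2.1}$$
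plus terms at $t=\pm\epsilon$.

Choose smooth functions $\sigma_j(t)$ which vanish near $0$, equal $t$ for $|t|\ge1/j$, and satisfy $0\le\sigma_j'\le3$. Replacing $\gamma_t$ by $\gamma_{\sigma_j(t)}$ gives smooth metrics $g_j$ on $M$ which converge uniformly to the glued metric. Formula (2.1) holds for $g_j$ as well. Its coefficients are bounded independently of $j$, and are unchanged for $|t|\ge1/j$. By the Hölder and Sobolev inequalities,
$$|E_{g_j}(\varphi)-E(\varphi)|\le\eta_j\|\varphi\|^2_{H^1(\text{collars})},\qquad\eta_j\to0.\tag{2.2}$$
Formula (2.1) also gives $\|\varphi\|_{H^1}^2\le E(\varphi)+C\|\varphi\|^2_{L^6}$. If $Y_0$ is the infimum in the statement, it follows for large $j$ that
$$E_{g_j}(\varphi)\ge\big((1-\eta_j)Y_0-C\eta_j\big)\|\varphi\|_{L^6}^2 .$$
The volume forms converge uniformly, so $Y(M)\ge Y_0$. QED

## §3. Geometry of the Interstice

3.1. Let $r$ be embedded. Put $(\operatorname{sn}s,\operatorname{cs}s)=(s,1)$ if $\kappa=0$, and $(\sinh s,\cosh s)$ if $\kappa=-1$. The edges are covered by the balls. Hence, away from the finitely many points of tangency, $N$ is a smooth manifold with $R=6\kappa$. Its boundary has mean curvature $-H_v$ along $\Sigma_v$, where $H_v=2\operatorname{cs}r_v/\operatorname{sn}r_v$. Also $|\Sigma_v|=\Omega_v\operatorname{sn}^2r_v$. Set
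$$a_v=\max(\Omega_v\operatorname{cs}^2r_v-4\pi,\,0),\qquad b_v=4\sqrt{4\pi+a_v}.$$
Then
$$2H_v|\Sigma_v|^{1/2}=4\sqrt{\Omega_v}\operatorname{cs}r_v\le b_v,\qquad W(r)=|\kappa|\operatorname{vol}(N)+\sum_v\nu(a_v).\tag{3.1}$$

The sphere $\Sigma_v$ has a cone point at each point of tangency. The angle there is the cone angle $2\pi\beta$ of the corresponding edge. By the uniformization theorem we identify $\Sigma_v$ conformally with $\partial B$, once and for all. Its metric becomes $w_v^4$ times the round metric, where $w_v$ is smooth and positive away from the cone points. Near a cone point $p$, with the round distance,
$$w_v\ \text{ is comparable to }\ \operatorname{dist}(\cdot,p)^{(\beta-1)/2}.\tag{3.2}$$

3.2. Near a point of tangency, use cylindrical coordinates $(s,\theta,z)$ about the edge, with $\theta\in\mathbf R/2\pi\mathbf Z$. The metric is
$$ds^2+\operatorname{cs}^2\!s\;dz^2+\beta^2\operatorname{sn}^2\!s\;d\theta^2 .$$
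The interstice is $\{-f_-(s)\le z\le f_+(s)\}$, where $f_\pm$ are smooth even functions which vanish at $0$ and are positive elsewhere. For small $\delta>0$, let $N^\delta$ and $\Sigma_v^\delta$ be what remains of $N$ and $\Sigma_v$ when the part $\{s<\delta\}$ is removed at every point of tangency.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals 1 on $[0,1/3]$ and 0 on $[2/3,\infty)$. At every point of tangency, replace
$$\beta\ \text{ by }\ \beta_\delta(s)=\beta+(1-\beta)\chi(s/\delta),\qquad f_\pm(s)\ \text{ by }\ f_\pm(s)+\delta^2\chi(s/\delta).$$
The first change removes the cone singularity and the second separates the balls. We obtain a smooth compact Riemannian manifold $X_\delta$ which contains $N^\delta$ isometrically. Topologically it is $M$ with one open ball removed for each vertex. Its boundary spheres are denoted by $\partial_vX_\delta$. In particular $X_\delta$ is connected. So is $N^\delta$, because each cylinder $\{s\le\delta\}$ meets it in a connected annulus.

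For $\varphi\in H^1(X_\delta)$ write
$$G=\int_{X_\delta}|\nabla\varphi|^2,\qquad J_v=\|\varphi\|^2_{L^4(\partial_vX_\delta)} .$$

**Lemma 3.1.** *(a) The identity map of $\Sigma_v^\delta$ extends to a conformal diffeomorphism $\partial_vX_\delta\to\partial B$. Thus the metric of $\partial_vX_\delta$ is $w_{v,\delta}^4$ times the round metric, where $w_{v,\delta}$ is smooth and positive, and equals $w_v$ on $\Sigma_v^\delta$.*

*(b) There is a constant $C$, independent of $\delta$ and $\varphi$, such that*
$$E_{X_\delta}(\varphi)\ge8G+6\kappa\int_{N^\delta}\varphi^2-\sum_v2H_v\int_{\Sigma_v^\delta}\varphi^2-C\delta\Big(G+\sum_vJ_v\Big).$$

**Proof.** (a) A disk $\{s\le\delta\}$ in $\Sigma_v$ and the disk which replaces it both have metrics of the form $d\sigma^2+k(\sigma)^2d\theta^2$. On each of them use the coordinate $\xi=\int d\sigma/k$, measured from the boundary circle. Then $(\xi,\theta)$ maps the punctured disk conformally onto a half-infinite cylinder. Matching these coordinates gives a conformal map between the punctured disks. It is the identity near the boundary circle, where the two disks coincide, and it extends over the center by the removable singularity theorem.

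(b) Let $U=\{s\le\delta\}$ be one of the cylinders in $X_\delta$, and let $U'=U\cap\partial X_\delta$. It suffices to bound $\int_U|R|\varphi^2$ and $\int_{U'}|H|\varphi^2$.

Put $k=\beta_\delta\operatorname{sn}s$. On $U$,
$$R=-2\Big(\frac{\operatorname{cs}''}{\operatorname{cs}}+\frac{k''}k+\frac{\operatorname{cs}'\,k'}{\operatorname{cs}\,k}\Big).$$
The derivatives of $\beta_\delta$ vanish for $s\le\delta/3$. Hence $|k'/k|\le C/s$ and $|R|\le C\delta^{-2}$.

The mean curvature of $U'$ is the sum of two terms. One is the curvature of the profile curve in the $(s,z)$-plane. It is bounded, because the modified functions $f_\pm$ are bounded in $C^2$. The other is $k'/k$ times the $s$-component of the unit normal, and this component is $O(s)$. Hence $|H|\le C$. The area of $U'$ is at most $C\delta^2$, so
$$\int_{U'}\varphi^2\le C\delta\,\|\varphi\|^2_{L^4(U')}.$$

Finally, $U$ is a union of segments in the $z$-direction, of length at most $C\delta^2$, which end on $U'$. Integrating along them gives
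$$\int_U\varphi^2\le C\delta^2\int_{U'}\varphi^2+C\delta^4\int_U|\nabla\varphi|^2 .$$
Therefore
$$\int_U|R|\varphi^2+2\int_{U'}|H|\varphi^2\le C\delta\|\varphi\|^2_{L^4(U')}+C\delta^2\int_U|\nabla\varphi|^2 .$$
Summing over the cylinders proves (b). QED

## §4. A Proof of Theorem 1.1

4.1. Write $W=W(r)$. Suppose first that $r$ is not singular. Then $K_v=0$ for all $v$, and $W=|\kappa|\operatorname{vol}(M,r)$. The smooth metric $r$ has $R=6\kappa$, so Hölder's inequality gives $Y(M)\ge-6W^{2/3}$.

It remains to prove that if $Y(M)\le-6W^{2/3}$, then $r$ is not singular.

4.2. Extend $w_{v,\delta}$ to a smooth positive function $u_v$ on the closed ball $B$, and give $B$ the metric $u_v^4\,|dx|^2$. By lemma 3.1(a), its boundary is isometric to $\partial_vX_\delta$. Glue these balls to $X_\delta$. Every homeomorphism of $S^2$ extends over the ball, so the resulting closed manifold $M_\delta$ is homeomorphic to $M$. Since the dimension is three, it is diffeomorphic to $M$.

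For $\varphi\in H^1(M_\delta)$, put $\psi_v=u_v\varphi$ on the ball at $v$. By conformal invariance,
$$E(\varphi)=E_{X_\delta}(\varphi)+\sum_vE_B(\psi_v),\qquad J_v=\|\psi_v\|^2_{L^4(\partial B)},$$
$$\|\varphi\|^6_{L^6(M_\delta)}=\int_{X_\delta}\varphi^6+\sum_v\int_B\psi_v^6 .$$
Define
$$P_v=E_B(\psi_v)+6\nu(a_v)^{2/3}\|\psi_v\|^2_{L^6(B)}-b_vJ_v,\qquad Q_v=b_vJ_v-2H_v\int_{\Sigma_v^\delta}\varphi^2 .$$
We have $P_v\ge0$ by lemma 2.1, and $Q_v\ge0$ by (3.1) and the Cauchy–Schwarz inequality. Hölder's inequality, first for integrals and then for sums, gives
$$|\kappa|\int_{N^\delta}\varphi^2+\sum_v\nu(a_v)^{2/3}\|\psi_v\|^2_{L^6(B)}\le W^{2/3}\|\varphi\|^2_{L^6(M_\delta)} .$$
Put $Z(\varphi)=G+\sum_vE_B(\psi_v)$. Lemma 2.1 with $a=0$ shows that $G+\sum_vJ_v\le Z(\varphi)$. Combining these facts with lemma 3.1(b), we obtain
$$E(\varphi)+6W^{2/3}\|\varphi\|^2_{L^6(M_\delta)}\ \ge\ 8G+\sum_v(P_v+Q_v)-C\delta\,Z(\varphi).\tag{4.1}$$

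4.3. Now assume $Y(M)\le-6W^{2/3}$. By lemma 2.2, the infimum of the left side of (4.1) over functions of $L^6$ norm 1 is at most 0. For fixed $\delta$, the Poincaré and Sobolev inequalities give $\|\varphi\|_{L^6}^2\le C_\delta Z(\varphi)$. Hence there is a function $\varphi=\varphi_\delta$ with $Z(\varphi)=1$ for which the left side of (4.1) is at most $\delta$. Replacing $\varphi$ by $|\varphi|$, we may assume $\varphi\ge0$. Then (4.1) gives
$$G\to0,\qquad P_v\to0,\qquad Q_v\to0\qquad\text{as }\delta\to0.\tag{4.2}$$

Fix a small $\epsilon>0$. The set $N^\epsilon$ is a compact connected Lipschitz domain, contained in $X_\delta$ for $\delta\le\epsilon$. On it the gradients of $\varphi_\delta$ tend to 0 in $L^2$, and the traces on $\Sigma_v^\epsilon$ are bounded because $J_v\le1$. So along a sequence $\delta\to0$, the functions $\varphi_\delta$ converge to one constant $c\ge0$ in $H^1(N^\epsilon)$, for every small $\epsilon$. Their traces converge in $L^2(\Sigma_v^\epsilon)$. The integral of $\varphi_\delta^2$ over $\Sigma_v^\delta\setminus\Sigma_v^\epsilon$ is at most $C\epsilon J_v\le C\epsilon$. It follows that $\int_{\Sigma_v^\delta}\varphi_\delta^2\to c^2|\Sigma_v|$. Since $Q_v\to0$,
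$$b_vJ_v\to2H_v\,c^2|\Sigma_v|.\tag{4.3}$$
If $c=0$, then $E_B(\psi_v)\le P_v+b_vJ_v\to0$ for all $v$. Together with $G\to0$, this contradicts $Z(\varphi_\delta)=1$. Thus $c>0$.

4.4. Fix a vertex $v$. The functions $\psi_v$ are bounded in $H^1(B)$. After passing to a subsequence they converge weakly to some $\psi\ge0$, and their traces converge in $L^2(\partial B)$. On $\Sigma_v^\delta$ we have $\psi_v=w_v\varphi_\delta$. Hence the trace of $\psi$ is $cw_v$, and
$$\|\psi\|^2_{L^4(\partial B)}=c^2|\Sigma_v|^{1/2}>0 .$$
By weak lower semicontinuity, (4.2), (4.3) and (3.1),
$$E_B(\psi)+6\nu(a_v)^{2/3}\|\psi\|^2_{L^6(B)}\ \le\ 2H_vc^2|\Sigma_v|\ \le\ b_v\|\psi\|^2_{L^4(\partial B)} .$$
So $\psi$ gives equality in lemma 2.1, and is smooth and positive on the closed ball. Therefore $w_v$ is bounded above and below by positive constants. By (3.2), $\beta=1$ for every edge at $v$. Since $v$ was arbitrary, $r$ is not singular. QED

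## §5. Proofs of Theorems 1.2 and 1.3

5.1. In theorem 1.2(a) we have $W(r)=0$. If $r$ is singular, theorem 1.1 gives $Y(M)>0$. Otherwise $r$ is smooth and flat. This proves (a).

For (b) and (c) we use the following consequence of Perelman's work ([Pe]; see [KL, §93] and [AST]): *if $M$ is a closed orientable 3-manifold with $\|M\|>0$, then $Y(M)=-6(v_3\|M\|)^{2/3}$.* With theorem 1.1 this gives
$$v_3\|M\|\le W(r),\quad\text{strictly if $r$ is singular and $W(r)>0$.}\tag{5.1}$$
For non-orientable $M$, apply (5.1) to the lifted packing on the orientable double cover. Both sides double, so (5.1) holds for $M$.

If $a=4\pi\sinh^2\rho$, then $\nu'(a)=\frac12\tanh\rho$. This is at most $\frac12\sqrt{a/4\pi}$, so $\nu(a)\le a^{3/2}/(6\sqrt\pi)$. This proves (b).

The same formula shows that $\nu$ is non-decreasing and convex. In (c), put $\lambda_v=\Omega_v/4\pi\le1$. Then
$$\nu(|\Sigma_v|-K_v)\le\nu(\lambda_v\,4\pi\sinh^2r_v)\le\lambda_v\,\nu(4\pi\sinh^2r_v)=\operatorname{vol}(C_v).$$
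Hence $0<W(r)\le\operatorname{vol}(M,r)$. By (5.1), the inequality in (c) holds, and it is strict when $r$ is singular. When $r$ is not singular, it is a hyperbolic metric and its volume is $v_3\|M\|$. QED

5.2. To prove theorem 1.3, take all radii equal. The packing is then embedded and all tetrahedra are regular. A regular tetrahedron with dihedral angle $\theta$ has solid angles $3\theta-\pi$.

In the Euclidean case the solid angle is $\alpha=3\arccos\frac13-\pi=0.5512\ldots$, and $22\alpha<4\pi$. So if $m\le22$, then all $K_v>0$ and theorem 1.2(a) applies. In a simplicial triangulation a vertex of degree $d$ lies in $2d-4$ tetrahedra, which is at most 22 when $d\le13$. Aspherical 3-manifolds have no metric of positive scalar curvature [GL]. This proves (a).

If $m\ge23$, then $4\pi/m<\alpha$. So there is a regular hyperbolic tetrahedron with solid angle $4\pi/m$, that is, with $\theta=\frac\pi3+\frac{4\pi}{3m}$. The resulting packing has all $K_v\ge0$. It is singular, because $2\pi/6<\theta<2\pi/5$. Now (b) follows from theorem 1.2(c).

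For (c), first take a triangulation with the least number $n_0$ of tetrahedra. It has one vertex: by [JR] this is true for every closed orientable irreducible 3-manifold other than $S^3$, $\mathbf RP^3$ and $L(3,1)$. So $m=4n_0$. Then (a) gives $n_0\ge6$, and (b) gives the inequality for $n_0$. By the Schläfli formula,
$$\tau(\theta)=v_3-3\int_{\pi/3}^\theta l(\vartheta)\,d\vartheta,\qquad\cosh l(\vartheta)=\frac{\cos\vartheta}{1-2\cos\vartheta}.\tag{5.2}$$
Thus $n\,\tau(\frac\pi3+\frac\pi{3n})$ increases with $n$, and the inequality holds for all $n\ge n_0$. The asymptotic formula follows from (5.2), since $l(\frac\pi3+x)=-\log x+O(1)$ as $x\to0$. QED

5.3. **Remark.** By (5.2), the bound in theorem 1.3(c) is about $0.86$ for $n=8$ and about $10.65$ for $n=21$. The second number is less than the volume $11.199\ldots$ of the Weber–Seifert space, which gives the bound $n\geq 22$ quoted in 1.3. The first is less than the smallest volume $0.9427\ldots$ of a closed orientable hyperbolic 3-manifold [GMM]. So such a manifold needs at least 9 tetrahedra. Likewise, by theorem 1.3(a), a one-vertex triangulation of an aspherical manifold needs at least 6. Both 9 and 6 are the exact values found by computer enumeration (see [Ma]).

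## §6. A Proof of Theorem 1.4

6.1. Suppose all degrees are at most 13. Take the Euclidean packing with all $r_v=1$. The constructions of §3 and 4.2 are local, so they apply to this infinite triangulation. There are only finitely many combinatorial types of links. We make the same choices of $w_v$ and $u_v$ for vertices of the same type. All local constants are then uniform.

Put $q=\sqrt{22\alpha/4\pi}<1$. By (3.1) and lemma 2.1 with $a=0$,
$$2H_v\int_{\Sigma_v^\delta}\varphi^2\le4\sqrt{\Omega_v}\,J_v\le q\,E_B(\psi_v).$$
Hence lemma 3.1(b) gives $E(\varphi)\ge(1-q-C\delta)Z(\varphi)$ for compactly supported $\varphi$. Fix $\delta$ so that this coefficient is positive.

The part of $X_\delta$ in a tetrahedron is a connected Lipschitz domain, of one of finitely many isometry types, and part of its boundary lies on the glued balls. The Poincaré inequality on these domains gives $Z(\varphi)\ge c\|\varphi\|^2_{H^1}$ with $c>0$. Now smooth all the gluing spheres as in lemma 2.2, using one large $j$. By (2.2) we get a smooth Riemannian manifold $(X,g)$ and a constant $c_0>0$ such that
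$$\int_X(8|\nabla\varphi|^2+R\varphi^2)\ge c_0\int_X\varphi^2\quad\text{for all compactly supported }\varphi.\tag{6.1}$$

Since there are finitely many local models, $X$ is complete, has bounded geometry, and is quasi-isometric to the 1-skeleton. By the hypotheses it has polynomial volume growth. Moreover there is a homeomorphism $X\to\mathbf R^3$ which sends unit balls to sets of bounded diameter. Averaging with a partition of unity gives a Lipschitz map at bounded distance from it. This map is proper and has degree $\pm1$.

6.2. The manifold $X$ is spin. Let $D$ be its Dirac operator, and let $d$ be the distance from a base point. We use two known facts.

(i) *If a complete spin 3-manifold has a proper Lipschitz map of non-zero degree to $\mathbf R^3$, then 0 lies in the spectrum of $D$.* Indeed, the coarse index of $D$ maps to a non-zero multiple of that of $\mathbf R^3$, while it vanishes if $D$ is invertible. See [Ro].

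(ii) *On a manifold of bounded geometry and polynomial volume growth, the following holds for large $p$. For a dense set of $\lambda$ in the spectrum of $D$, the equation $D\Psi=\lambda\Psi$ has a non-zero solution with $(1+d)^{-p}\Psi\in L^2$.* This is the generalized eigenfunction expansion, which applies because $(1+d)^{-p}(1+D^2)^{-1}$ is a Hilbert–Schmidt operator. See [Sh].

So there is such a solution $\Psi$ with $\frac83\lambda^2<c_0$.

6.3. We finish with the calculation underlying Hijazi's inequality [Hi]. Let $f=|\Psi|$, and let $\widetilde\nabla_e\Psi=\nabla_e\Psi+\frac\lambda3e\cdot\Psi$. This connection is metric, and $\sum_ie_i\cdot\widetilde\nabla_{e_i}\Psi=0$ for an orthonormal frame. Taking $e_1$ along $\nabla f$, we get $|\widetilde\nabla\Psi|^2\ge\frac32|\widetilde\nabla_{e_1}\Psi|^2\ge\frac32|\nabla f|^2$. The Lichnerowicz formula reads
$$\tfrac12\Delta f^2=|\widetilde\nabla\Psi|^2+\big(\tfrac R4-\tfrac23\lambda^2\big)f^2 .$$
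It follows that $u=(f^2+\epsilon)^{1/4}$ satisfies $8\Delta u\ge(R-\frac83\lambda^2)f^2u^{-3}$. Put $\varphi=\eta u$ in (6.1), where $\eta$ is Lipschitz with compact support. Integrating by parts and letting $\epsilon\to0$, we obtain
$$\big(c_0-\tfrac83\lambda^2\big)\int_X\eta^2f\le8\int_X|\nabla\eta|^2f .$$
For every $\mu>0$ the integral $\int_Xe^{-2\mu d}f$ is positive and finite. Take $\eta=\max(e^{-\mu d}-e^{-\mu L},0)$ and let $L\to\infty$. This gives $c_0-\frac83\lambda^2\le8\mu^2$, which is false for small $\mu$. QED

## Reference

[AST] Agol, I.; Storm, P. A.; Thurston, W. P., Lower bounds on volumes of hyperbolic Haken 3-manifolds. J. Amer. Math. Soc. 20 (2007), 1053–1077.

[BRT] Burton, B. A.; Rubinstein, J. H.; Tillmann, S., The Weber–Seifert dodecahedral space is non-Haken. Trans. Amer. Math. Soc. 364 (2012), 911–932.

[CL] Carlen, E. A.; Loss, M., On the minimization of symmetric functionals. Rev. Math. Phys. 6 (1994), 1011–1032.

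[CR] Cooper, D.; Rivin, I., Combinatorial scalar curvature and rigidity of ball packings. Math. Res. Lett. 3 (1996), 51–60.

[DO] Delgado-Friedrichs, O.; O'Keeffe, M., Isohedral simple tilings: binodal and by tiles with ≤16 faces. Acta Cryst. A61 (2005), 358–362.

[Es] Escobar, J. F., Sharp constant in a Sobolev trace inequality. Indiana Univ. Math. J. 37 (1988), 687–698.

[GH] Ge, H.; Hua, B., 3-dimensional combinatorial Yamabe flow in hyperbolic background geometry. arXiv:1805.10643.

[GJS] Ge, H.; Jiang, W.; Shen, L., On the deformation of ball packings. arXiv:1805.10573.

[Gl] Glickenstein, D., A combinatorial Yamabe flow in three dimensions. Topology 44 (2005), 791–808.

[GL] Gromov, M.; Lawson, H. B., Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. Publ. Math. IHÉS 58 (1983), 83–196.

[GMM] Gabai, D.; Meyerhoff, R.; Milley, P., Minimum volume cusped hyperbolic three-manifolds. J. Amer. Math. Soc. 22 (2009), 1157–1215.

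[He] Herzlich, M., A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds. Comm. Math. Phys. 188 (1997), 121–133.

[Hi] Hijazi, O., A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors. Comm. Math. Phys. 104 (1986), 151–162.

[JR] Jaco, W.; Rubinstein, J. H., 0-efficient triangulations of 3-manifolds. J. Differential Geom. 65 (2003), 61–168.

[KL] Kleiner, B.; Lott, J., Notes on Perelman's papers. Geom. Topol. 12 (2008), 2587–2855.

[Ku] Kusner, R., The number of faces in a minimal foam. Proc. Roy. Soc. London Ser. A 439 (1992), 683–686.

[KuL] Kühnel, W.; Lassmann, G., The rhombidodecahedral tessellation of 3-space and a particular 15-vertex triangulation of the 3-dimensional torus. Manuscripta Math. 49 (1984), 61–77.

[LLN] Lee, S.; Lim, G.; Nevo, E., The minimum size of the 3-dimensional torus. arXiv:2611.15358.

[LM] Li, C.; Mantoulidis, C., Positive scalar curvature with skeleton singularities. Math. Ann. 374 (2019), 99–131.

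[Lu] Luo, F., Combinatorial Yamabe flow on surfaces. Commun. Contemp. Math. 6 (2004), 765–780.

[Ma] Matveev, S., Algorithmic topology and classification of 3-manifolds. Springer, Berlin, 2003.

[Mi] Miao, P., Positive mass theorem on manifolds admitting corners along a hypersurface. Adv. Theor. Math. Phys. 6 (2002), 1163–1182.

[MN] Maggi, F.; Neumayer, R., A bridge between Sobolev and Escobar inequalities and beyond. arXiv:1609.02346.

[Pe] Perelman, G., Ricci flow with surgery on three-manifolds. arXiv:math/0303109.

[Ro] Roe, J., Index theory, coarse geometry, and topology of manifolds. CBMS Regional Conference Series 90, Amer. Math. Soc., 1996.

[Sh] Shubin, M. A., Spectral theory of elliptic operators on non-compact manifolds. Astérisque 207 (1992), 35–108.

[St] Stone, D. A., Geodesics in piecewise linear manifolds. Trans. Amer. Math. Soc. 215 (1976), 1–44.

[SY] Schoen, R.; Yau, S. T., Existence of incompressible minimal surfaces and the topology of three-dimensional manifolds with nonnegative scalar curvature. Ann. of Math. (2) 110 (1979), 127–142.

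[Th] Thurston, W. P., The geometry and topology of three-manifolds. Princeton lecture notes, 1980.

[Xu] Xu, X., On the global rigidity of sphere packings on 3-dimensional manifolds. arXiv:1611.08835.

## Appendix A. A Proof of Lemma 2.1

We use the following theorem ([CL, theorem 3.1]; another proof is in [MN, theorem 1.1]). It is stated there on the half-space, and we have transferred it to the ball by a Möbius transformation.

**Theorem (Carlen–Loss).** *For every $x>0$, the energy $E_B$ attains its minimum among functions with $\|\psi\|_{L^6(B)}=1$ and $\|\psi\|^2_{L^4(\partial B)}=x$. Every non-negative minimizer is smooth and positive on the closed ball, and the metric $\psi^4|dx|^2$ is homothetic to a geodesic ball in $\mathbf S^3$, $\mathbf R^3$ or $\mathbf H^3$.*

Consider a geodesic ball of radius $\rho$ in the space of curvature $k\in\{1,0,-1\}$. Let $V$, $A$ and $H$ be its volume, boundary area and mean curvature. After scaling to volume 1, the corresponding values of $x$ and of the energy are
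$$x=A^{1/2}V^{-1/3},\qquad y=(6kV+2HA)V^{-1/3}.$$
Derivatives in $\rho$ satisfy $V'=A$, $A'=HA$ and $H'=-H^2/2-2k$. Putting $b=2HA^{1/2}$, we find
$$x'=x\,\frac{3HV-2A}{6V},\qquad y'=b\,x',\qquad y-bx=6kV^{2/3}.$$
As long as $H>0$, the function $3V-2A/H$ has derivative $-4kA/H^2$, and it tends to 0 as $\rho\to0$. So $x'>0$ for $k=-1$ and $x'<0$ for $k=1$. The latter inequality is obvious when $H\le0$.

Order the balls as follows: the spherical ones with $\rho$ decreasing from $\pi$ to 0, then the Euclidean ball, then the hyperbolic ones with $\rho$ increasing from 0 to $\infty$. Along this family $x$ and $y$ are continuous and $x$ increases. The slope $dy/dx=b$ takes the values $8\sqrt\pi\cos\rho$, then $8\sqrt\pi$, then $8\sqrt\pi\cosh\rho$, so it increases too. Hence the minimal energy $y$ is a convex function of $x$, and it lies above each of its tangent lines.

Take the tangent line at the hyperbolic ball with $A=a$, or at the Euclidean ball if $a=0$. Its slope is $4\sqrt{4\pi+a}$, and we get
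$$y\ge4\sqrt{4\pi+a}\;x-6\nu(a)^{2/3}.$$
By homogeneity this is the inequality of lemma 2.1 for functions with non-zero trace. For non-zero functions with zero trace, the inequality is obvious and strict. Finally, a normalized function which gives equality minimizes $E_B$ for its own value of $x$. If it is non-negative, it is smooth and positive by the theorem. QED

## Appendix B. Criteria for Embeddedness

Suppose that, in every tetrahedron, each of the four balls misses the opposite face. Then the sector of each ball cut out by its corner lies inside the tetrahedron, and two such sectors meet only at their point of tangency. The sectors at $v$ fit together to form $C_v$, so the packing is embedded.

In a regular Euclidean or hyperbolic tetrahedron, the altitude exceeds the circumradius, which exceeds half the edge length. So packings with equal radii are embedded.

Now consider a Euclidean tetrahedron $v_1v_2v_3v_4$ with radii $r_1,\dots,r_4$, and suppose that the first ball meets the opposite face. The boundary of this face is covered by the other three balls, so the first ball misses it. Hence the point $p$ of the face nearest to $v_1$ is the foot of the altitude, and $|p-v_1|\le r_1$. For $j=2,3,4$,
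$$|p-v_j|^2-r_j^2=(r_1+r_j)^2-|p-v_1|^2-r_j^2\ge2r_1r_j .$$
The incircle of the face touches the sides at the points of tangency. By Heron's formula, its radius $\varrho$ satisfies $\varrho^2=r_2r_3r_4/(r_2+r_3+r_4)$. The three radii to the points of tangency cut the face into three kites. If $p$ lies in the kite at $v_j$, then $|p-v_j|^2\le r_j^2+\varrho^2$. With $\{j,k,l\}=\{2,3,4\}$ we obtain
$$2r_1\le\frac{r_kr_l}{r_2+r_3+r_4}<\frac12\max(r_k,r_l).$$
Thus some radius adjacent to $r_1$ exceeds $4r_1$. So a Euclidean packing whose adjacent radii have ratio at most 4 is embedded. QED
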